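\documentclass{amsart}
\usepackage{amssymb,amsthm,amsmath}

\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fs}{\mathfrak s}
\newcommand{\ft}{\mathfrak t}
\newcommand{\aut}{\mathfrak{aut}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\Ad}{{\rm Ad}}
\newcommand{\ad}{{\rm ad}}
\newcommand{\im}{{\rm im}\,}
\newcommand{\id}{{\rm id}}
\newcommand{\re}{{\rm Re}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cZ}{\mathcal{Z}}

\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{exam}{Example}

\begin{document}
\title[Essential transformations of CR geometries]{On essential transformations of CR geometries of hypersurface type}
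\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study closed real--analytic non--degenerate CR geometries of hypersurface type whose group of CR transformations preserves no contact form, not even up to sign. We prove that in Lorentzian signature the only simply connected geometry of this kind is the hyperquadric. We construct simply connected non--flat ones in every signature $(p,q)$ with $p,q\geq 2$. This decides the CR Lichnerowicz conjecture for simply connected real--analytic manifolds in all signatures. We also construct a closed simply connected non--flat Lorentzian CR geometry with a non--compact group of CR transformations.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{GZ}, Gregorovi\v c and Zalabov\'a studied non--degenerate CR geometries of hypersurface type with a symmetry at each point. Unlike Kaup and Zaitsev \cite{KZ}, they do not assume an invariant metric. They prove that the curvature supplies one: after passing to a covering, the symmetries of a non--flat geometry preserve a contact form and its Webster metric. Their examples show that this can fail for flat geometries. One may ask whether the symmetries are needed at all, that is, whether all CR transformations of a non--flat geometry have to preserve a common contact form.

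For closed manifolds, this question is the CR version of the Lichnerowicz conjecture. The original conjecture in Riemannian conformal geometry was proved by Obata and Ferrand \cite{Ob,Fe}. For a definite Levi form, the answer is positive by the work of Webster and Schoen \cite{We,Sc}, see also \cite{F1}. Alt \cite{Al} formulated the conjecture for all parabolic geometries. Following Frances \cite{F2}, Case, Curry and Matveev \cite{CCM} constructed closed CR counterexamples in the signatures $(p,q)$ with $2\leq p\leq q$. These are quotients of Hopf type with infinite fundamental group. In the Lorentzian signature $(1,q)$ they found only non--compact examples, and the closed case was left open.

We prove in Theorem \ref{main} that the conjecture holds for closed real--analytic CR geometries of signature $(1,q)$ with finite fundamental group, for all $q\geq1$. In particular, the hyperquadric is the only simply connected one without an invariant contact form (up to sign). Theorem \ref{structure} describes the group of CR transformations in the non--flat case. The fundamental group enters only through the monodromy of local infinitesimal automorphisms, and it is enough that this monodromy is finite. We do not decide the Lorentzian case for infinite monodromy, or for geometries that are merely smooth.

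The closest earlier result is the theorem of Melnick and Pecastaing \cite{MP} that the conformal group of a closed simply connected analytic Lorentzian manifold is compact. It extends a theorem of D'Ambra \cite{DA} on isometry groups. Like these authors, we start from the theory of Gromov \cite{Gr}, and we use developments of curves as in \cite{F1,FM,CM}. The CR problem differs in two ways. Non--flat Lorentzian CR geometries can have attracting fixed points \cite{CCM}, so these cannot be excluded by a local argument. Moreover, the group need not be compact, as Example \ref{k3} shows. Our main tools are Lemma \ref{base}, which says that the curvature determines its own base point, the rescaling argument of Lemma \ref{rescale}, and a comparison of the two ends of an orbit in Proposition \ref{orbits}.

Finally, Example \ref{hopf} provides counterexamples on $S^3\times S^{2p+2q-2}$ for all $p,q\geq2$. Thus the conjecture holds for simply connected analytic manifolds of signature $(p,q)$, $p\leq q$, exactly when $p\leq1$, see Corollary \ref{all}.

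\section{CR geometries of hypersurface type}

\subsection{CR geometries and scales}

By a \emph{CR geometry} we mean a connected manifold $M$ of dimension $2n+1$, $n\geq2$, with an integrable CR structure $(\cH,J)$ of codimension one whose Levi form is non--degenerate of signature $(p,q)$, where $p\leq q$ and $p+q=n$. We call it \emph{Lorentzian} if $p=1$. We write $\Aut(M)$ for the Lie group of CR transformations and $\aut(M)$ for the Lie algebra of infinitesimal automorphisms. The manifold $M$ is always closed, so these vector fields are complete.

\begin{defn}
A \emph{scale} is a smooth norm on the line bundle $TM/\cH$, i.e., a contact form given locally up to sign. A group of CR transformations is \emph{essential} if it preserves no scale.
\end{defn}

If $p<q$, then the Levi form orients $TM/\cH$, and an invariant scale is the same thing as an invariant contact form. It then gives an invariant Webster metric. Until the end of Section \ref{abelian}, we assume that $TM/\cH$ is oriented and we consider only transformations that keep the orientation.

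\subsection{The Cartan connection}

We recall some facts from \cite[Sections 1.5 and 4.2.4]{CS}. Let $V=\C e_0\oplus\C^n\oplus\C e_\infty$ carry a Hermitian form $\langle\,,\rangle$ of signature $(p+1,q+1)$, where $e_0,e_\infty$ are null vectors orthogonal to $\C^n$. Let $G=PSU(p+1,q+1)$ and let $P$ be the stabilizer of $\C e_0$. The hyperquadric $G/P$ is the \emph{standard model}. The element $E\in\fg$ acting by $1,0,-1$ on the three summands of $V$ defines the grading $\fg=\fg_-\oplus\fg_0\oplus\fp_+$. For $h\in P$, we write $\chi(h)$ for the absolute value of its eigenvalue on $e_0$.

A CR geometry has a canonical Cartan connection $\omega$ on a principal $P$--bundle $\cG\to M$, whose elements we call \emph{frames}. The curvature is a $P$--equivariant function $\kappa:\cG\to\K$, where $\K\subset\wedge^2(\fg/\fp)^*\otimes\fg$ is the sum of the eigenspaces of $E$ with eigenvalues at least $2$. The component of eigenvalue $2$ is the Chern--Moser tensor $W$, which vanishes identically if and only if $M$ is flat. The iterated derivatives $D^k\kappa$ along the vector fields $\omega^{-1}(\xi)$, $\xi\in\fg$, are $P$--equivariant functions with values in the $G$--modules $\otimes^k\fg^*\otimes\wedge^2\fg^*\otimes\fg$. If $M$ is analytic and non--flat, then some $D^k\kappa$ is non--zero at each frame.

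CR transformations act freely on $\cG$ and preserve $\omega$. For $Y\in\aut(M)$ and $u\in\cG$, we put $\iota_u(Y)=\omega(Y(u))\in\fg$. This value determines $Y$. It lies in $\fp$ exactly when $Y$ vanishes at the underlying point. In that case, the flow of $Y$ maps $u$ to $u\exp(t\iota_u(Y))$, and so $\iota_u(Y)$ commutes with $\iota_u(Y')$ whenever $Y'$ commutes with $Y$. We will often use that the characteristic polynomial of $\iota(Y)$ is a continuous function on $M$, invariant under all transformations that preserve $Y$.

For a frame $v$ and small $\xi\in\fg_-$, let $\sigma(\xi)$ be the image of $v$ under the time one flow of $\omega^{-1}(\xi)$. The projection of $\sigma$ to $M$ defines \emph{normal coordinates}. We write $\omega^v=\sigma^*\omega$, $\kappa^v=\kappa\circ\sigma$ and $Y^v=\iota(Y)\circ\sigma$. If $\iota_v(X)=s\in\fg_0$, then the flow of $X$ is the linear flow $\Ad(\exp ts)$ in these coordinates. Moreover, $\omega^v$ and $\kappa^v$ are then equivariant with respect to $\exp(ts)$, and so is $Y^v$ for each $Y$ commuting with $X$.

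The \emph{development} of a curve $u(\tau)$ in $\cG$ is the curve $g(\tau)$ in $G$ with $g(0)=e$ and $g^{-1}\dot g=\omega(\dot u)$. Its projection to $G/P$ depends only on $u(0)$ and on the underlying curve in $M$. Each germ of a curve at the origin of $G/P$ arises in this way from a unique germ in $M$. A $P$--equivariant field $U(u)$ of subspaces of $V$ is \emph{parallel} if $g(\tau)U(u(\tau))$ is constant along every curve.

\begin{lemma}\label{bounded}
Let $f_\tau$, $0\leq\tau<1$, be a smooth family of CR transformations with $f_0=\id$, and suppose that $f_\tau(x)$ extends to a smooth curve on $[0,1]$. Let $u$ be a frame at $x$, let $v(\tau)$ be a smooth lift of this curve to $\cG$ with $v(0)=u$, and write $f_\tau(u)=v(\tau)h(\tau)$ with $h(\tau)\in P$. If $g(\tau)$ is the development of $f_\tau(u)$, then $g(\tau)h(\tau)^{-1}$ is bounded, and $g(\tau)\cdot D^k\kappa(u)$ is bounded for each $k$.
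\end{lemma}
\begin{proof}
The curve $g(\tau)h(\tau)^{-1}$ is the development of $v(\tau)$, which is defined on $[0,1]$. Invariance and equivariance give $h(\tau)\cdot D^k\kappa(u)=D^k\kappa(v(\tau))$.
\end{proof}

\subsection{Orbits in the analytic case}

From now on, $M$ is real--analytic. Then the local infinitesimal automorphisms form a locally constant sheaf, see \cite{Am}, so they have a monodromy representation. We will need the condition
\begin{equation}\label{ext}
\text{each local infinitesimal automorphism extends to }M.
\end{equation}
It holds if $M$ is simply connected. The following is the Frobenius theorem of Gromov \cite{Gr}, in the form for Cartan geometries from \cite[Section 3]{Me}.

\begin{prop}\label{frob}
There is $r$ such that $\Phi=(\kappa,D\kappa,\dots,D^r\kappa)$ has the following properties. If $\Phi(u)=\Phi(u')$, then some local CR transformation maps $u$ to $u'$. Each vector in the kernel of $d\Phi$ is the value of a local infinitesimal automorphism.
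\end{prop}

Let $\fa$ be a maximal abelian subalgebra of $\aut(M)$. Let $A$ be the corresponding connected subgroup, which is closed, and let $T\subset A$ be its maximal torus, with Lie algebra $\ft$. We record the consequences of Proposition \ref{frob} that we use, cf. \cite{Gr,DA,MP}.

\begin{lemma*}\end{lemma*}
\begin{lemma}\label{tame}
Assume $(\ref{ext})$.
\begin{enumerate}
\item The group $\Aut(M)$ has finitely many components.
\item The orbits of $A$ are locally closed semianalytic submanifolds. Each non--empty compact $A$--invariant set contains a compact orbit.
\item The stabilizer $A_y$ of a point $y$ has finitely many components, and $\iota_v(\fa_y)$ is the Lie algebra of an algebraic subgroup of $P$ for each frame $v$ at $y$. Thus $A_y^0=T_y\times S_y$, where $T_y\subset T$ and $S_y$ is the vector group generated by the elements with real spectrum.
\item The orbit $Ay$ is compact if and only if $A=T\times S_y$.
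\end{enumerate}
\end{lemma}
\begin{proof}
Add the functions $\iota(Y_i)$ for a basis $Y_i$ of $\fa$ to the components of $\Phi$, and call the result $\Phi'$. By Proposition \ref{frob}, the local CR transformations preserving all $Y_i$ act transitively on each fiber of $\Phi'$. So the fiber is a submanifold, and its tangent vectors are values of local infinitesimal automorphisms commuting with $\fa$. These lie in $\fa$ by $(\ref{ext})$ and by maximality. Hence the components of the fibers are the $A$--orbits in $\cG$. In particular, $A_y$ is an open subgroup of the stabilizer of $\Phi'(v)$ in $P$. This gives (3), and (4) follows.

The $P$--orbit of $\Phi'(v)$ is semialgebraic and locally closed. Thus its preimage projects to a locally closed semianalytic set $F\subset M$. If $u_k\to u$ in this preimage, then $\Phi'(u_kh_k)=\Phi'(u)$ for some $h_k\to e$ in $P$. So the $A$--orbits in $F$ are open in $F$, and they are its components. An orbit is therefore open in its closure, and a minimal compact invariant set is a single orbit. This proves (2).

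The same argument applies to $\Phi$ and the identity component of $\Aut(M)$. Since $F$ and the stabilizer of $\Phi(v)$ have finitely many components, we get (1).
\end{proof}

\section{Isotropy of non--flat CR geometries}

In this section, $M$ is analytic, Lorentzian and non--flat. We fix null vectors $e_\pm\in\C^n$ with $\langle e_+,e_-\rangle=1$. Let $B\in\fg_0$ act by $\pm1$ on $e_\pm$ and by zero on their orthogonal complement. Each hyperbolic element of $\fp$ is $P$--conjugate to some $aE+bB$ with $b\geq0$.

\subsection{The curvature determines the base point}

\begin{lemma}\label{base}
If $\Psi=D^k\kappa(u)$ is non--zero and $C\in\fg$ annihilates $\Psi$, then $C\in\fp$.
\end{lemma}
\begin{proof}
Let $Q\subset\fg^*$ be the smallest subspace with $\Psi\in\otimes^k\fg^*\otimes\wedge^2Q\otimes\fg$. Then $\dim Q\geq2$, and $Q$ is invariant under $\exp(tC)$. It also annihilates $\fp$, so the trace form identifies it with a subspace of $\fp_+$. For $N\in\fp_+$, the Hermitian form $i\langle N\cdot,\cdot\rangle$ vanishes on $e_0^\perp$. If $C\notin\fp$, then $Q$ becomes a space of Hermitian forms that vanish on infinitely many hyperplanes $(\exp(tC)e_0)^\perp$.

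A non--zero Hermitian form that vanishes on two different hyperplanes has rank two, and its kernel is their intersection. It thus descends to a fixed two--dimensional quotient of $V$. There it is determined by three null lines up to a real factor. So $\dim Q\leq1$, a contradiction.
\end{proof}

The next lemma is standard. It applies also to open subsets of the standard model.

\begin{lemma}\label{grading}
Let $F$ be an analytic $P$--equivariant $\K$--valued function that is invariant under an infinitesimal automorphism $Y$. If $\iota_v(Y)\in\fp$ and its hyperbolic part is $P$--conjugate to $aE$ with $a\neq0$, then $F=0$.
\end{lemma}
\begin{proof}
The lowest non--zero derivative of $F$ at $v$ lies in $\otimes^k(\fg/\fp)^*\otimes\K$ and is annihilated by $\iota_v(Y)$. But all eigenvalues of $E$ on this module are positive.
\end{proof}

\subsection{Nilpotent elements}

Results close to the following one can be found in \cite{Ez,FM,CM,KT}. We include a short proof.

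\begin{lemma}\label{linear}
If $s=\iota_v(Y)\in\fp$ is nilpotent, then $e_0\notin\im s$. Consequently, the frame can be chosen so that $s$ annihilates $e_0$ and $e_\infty$.
\end{lemma}
\begin{proof}
Suppose that $e_0=s^jw$, where $j\geq1$ is maximal. Since $e_0$ does not lie in $\im s^{j+1}=(\ker s^{j+1})^\perp$, there is $w'\in\ker s^{j+1}$ with $\langle e_0,w'\rangle\neq0$. The vector $s^jw'\in\ker s\cap\im s$ is null and not orthogonal to $w$. Adding a multiple of it to $w$, we make $w$ null.

Then $c(\tau)=[\tau^j\exp(s/\tau)w]$ is a non--constant polynomial curve in $G/P$ with $c(0)=[e_0]$, and $\exp(ts)c(\tau)=c(\tau/(1+t\tau))$. Let $\gamma$ be the curve in $M$ that develops to $c$ from $v$. For $t\geq0$ and small $\tau>0$, the flow of $Y$ maps $\gamma(\tau)$ to $\gamma(\tau/(1+t\tau))$. Let $u$ be a frame at $x=\gamma(\tau)$, and take $\Psi=D^k\kappa(u)\neq0$. By Lemma \ref{bounded}, $\exp(t\iota_u(Y))\Psi$ is bounded for $t\geq0$. The element $\iota_u(Y)$ has the same characteristic polynomial as $s$. So it is nilpotent and annihilates $\Psi$. Lemma \ref{base} gives $Y(x)=0$, although the orbit of $x$ is not constant. This is a contradiction.

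Hence $\ker s=(\im s)^\perp$ contains a vector not orthogonal to $e_0$. Adding a multiple of $e_0$ makes it null, and an element of $P$ moves it to the line $\C e_\infty$.
\end{proof}

A non--zero nilpotent element $s\in\mathfrak{su}(1,q)$ annihilates exactly one null line in $\C^n$. This line is the image of the last non--zero power of $s$. An element $r\in\fg$ commuting with $s$ therefore preserves the line. It does so with an imaginary eigenvalue, because that power of $s$ is a multiple of $\langle\cdot,e\rangle e$ for a vector $e$ spanning the line.

\begin{lemma}\label{rescale}
Suppose that $s=\iota_v(Y)\neq0$ is nilpotent and annihilates $e_0$, $e_\infty$ and the null vector $e\in\C^n$. Let $R\in\aut(M)$ be such that $r=\iota_v(R)$ commutes with $s$ and preserves $\Pi=\C e_0+\C e$. Then the eigenvalue of $r$ on $\Pi/\C e$ is imaginary.
\end{lemma}
\begin{proof}
By the Jacobson--Morozov theorem, we may assume that $e=e_+$ and that a positive multiple of $B$ is the neutral element of an $\mathfrak{sl}_2$--triple with the raising element $s$. Put $H=E+B$. Its $1$--eigenspace in $V$ is $\Pi$, and its eigenvalues on $\fg_-$ are non--positive.

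The group $G_0$ acts on $\K$--valued functions on $\fg_-$, and $s$ annihilates $\kappa^v$. Decompose the Taylor series of $\kappa^v$ into eigencomponents of $E$. These are polynomials with eigenvalues at least $2$, and $s$ annihilates each of them. So they involve only non--negative eigenvalues of $B$. It follows that
$$\kappa^v=F_j+F_{j+1}+\dots,\qquad j\geq2,\quad F_j\neq0,$$
where $F_l$ is a \emph{polynomial} on which $H$ acts by $l$.

Consider the frames $v_t=v\exp(tH)$ for $t\to\infty$. Their normal coordinates are defined on a fixed neighborhood of $0\in\fg_-$, and $\kappa^{v_t}=\sum_le^{-lt}F_l$. So $\kappa^{v_t}\to0$ and $e^{jt}\kappa^{v_t}\to F_j$. Since $r$ preserves $\Pi$, it involves only non--negative eigenvalues of $\ad(H)$. Thus $\iota_{v_t}(R)$ tends to the component $r_0$ of $r$ that commutes with $H$.

Along a ray $\tau\xi$, the functions $I(\tau)=\tau\,\omega^v_{\tau\xi}(\zeta)$ and $R^v(\tau\xi)$ satisfy
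$$I'=\zeta+[I,\xi]+\kappa^v(\xi,I),\qquad (R^v)'=[R^v,\xi]+\kappa^v(\xi,R^v).$$
The same equations hold for $v_t$. Hence $\omega^{v_t}$ and $R^{v_t}$ converge to the corresponding objects for the standard model and its vector field $r_0$. The invariance of $\kappa$ under $R$ is a linear equation for $\kappa^{v_t}$ with coefficients given by $\omega^{v_t}$ and $R^{v_t}$. We multiply it by $e^{jt}$ and pass to the limit. We find that $F_j$, viewed as a $P$--equivariant function on $\exp(\fg_-)P\subset G$, is invariant under $r_0$. This holds near the origin, and so everywhere by analyticity.

Suppose that the eigenvalue in question has real part $a\neq0$. Then $r_0$, which agrees with $r$ on $\Pi$, has an eigenvector $e_0+ce$ for this eigenvalue. The only other eigenvalue of $r_0$ that is not imaginary is simple and has real part $-a$. Thus $[e_0+ce]$ is a zero of $r_0$ in the cell $\exp(\fg_-)P/P$, and the hyperbolic part of the isotropy there is conjugate to $aE$. Lemma \ref{grading} gives $F_j=0$, a contradiction.
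\end{proof}

\subsection{Hyperbolic elements}

\begin{lemma}\label{types}
Assume $(\ref{ext})$. If $S_y$ is not unipotent, then it has dimension one, and it is generated by some $X$ with $\iota_v(X)=aE+bB$ in a suitable frame, where $a\geq0$ and $b>0$.
\end{lemma}
\begin{proof}
The Lie algebra of $S_y$ is the sum of its hyperbolic and nilpotent parts. By Lemma \ref{grading} applied to $\kappa$, it contains no conjugate of $E$. So the hyperbolic part is a line spanned by some $aE+bB$ with $b>0$, and we may take $a\geq0$. The centralizer of this element in $\fg_0$ has no non--zero nilpotent elements. Thus the nilpotent part lies in $\fp_+$. Each non--zero element of $\fp_+$ has $e_0$ in its image, so this part is zero by Lemma \ref{linear}.
\end{proof}

We call such $X$ a \emph{contraction} at $y$ if $b\leq a$, and a \emph{saddle} if $b>a$. The eigenvalues of its linear part are $\pm b-a$, $-2a$ and, if $q>1$, also $-a$. For a contraction, we choose a small ball $O$ in the normal coordinates. It is mapped into itself for $t\geq0$, and it converges exponentially to its intersection with the zero set of $X$. The \emph{basin} $\cB$ is the open set of points whose orbits under $X$ enter $TO$.

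\begin{lemma}\label{basin}
Let $X$ be a contraction. For a frame $u$ over $\cB$, let $U(u)$ be the sum of the eigenspaces of $\iota_u(X)$ with negative eigenvalues.
\begin{enumerate}
\item $U$ is a parallel field of isotropic planes that are not orthogonal to $e_0$.
\item The trace of $\iota(X)$ on $U$ is $-a-b$. If $a=b$, then $\iota(X)$ acts on $U$ by $-a\,\id$.
\item Where $W\neq0$, the image $\ell$ of $U\cap e_0^\perp$ in $e_0^\perp/\C e_0$ is determined by $W$ alone.
\end{enumerate}
\end{lemma}
\begin{proof}
By invariance, it suffices to work in the frames $\sigma(\xi)$ over $O$. Put $L=aE+bB$. Let $\fg^{\leq0}$ and $\fg^{<0}$ be the sums of the eigenspaces of $\ad(L)$ with the indicated signs. Then $\fg_-\subset\fg^{\leq0}$. Let $t\to\infty$ in the equivariance of $\omega^v$, $\kappa^v$ and $X^v$ under $\exp(tL)$. We find that $\omega^v$ has values in $\fg^{\leq0}$ and that the values of $\kappa^v$ involve only non--positive eigenvalues of $L$. We also find that $X^v$ has values in $L+\fg^{<0}$, because $X^v=L$ on the kernel of $\ad(L)$. Therefore $U=\C e_-+\C e_\infty$ in these frames, and (1) and (2) follow.

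Since $E$ acts on $W$ by $2$, only negative eigenvalues of $B$ occur in $W$. This property is invariant under the stabilizer of $\ell=\C e_-$, so it depends only on $\ell$. If it held for a second null line too, we could take that line as $\C e_+$. Then only positive eigenvalues would occur in $W$ as well, and $W=0$.
\end{proof}

\section{Abelian groups of CR transformations}\label{abelian}

In this section, $M$ is analytic, Lorentzian and non--flat, and it satisfies $(\ref{ext})$. We keep the notation $\fa$, $A$, $T$ and assume $\fa\neq0$. The words `almost every' refer to a smooth volume on $M$.

\subsection{An invariant density}

Where a CR vector field is transverse to $\cH$, it normalizes a contact form. This observation is the starting point of \cite{We}, and we extend it as follows. Let $\cA_u\subset{\rm End}(V)$ be the unital complex algebra generated by $\iota_u(\fa)$. Put
$$\rho(u)=\sum|\langle\iota_u(Y_{i_1})\cdots\iota_u(Y_{i_k})e_0,e_0\rangle|,$$
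where we sum over all words of length at most $(n+2)^2$ in a basis $Y_i$ of $\fa$. These words span $\cA_u$. We have $\rho(uh)=\chi(h)^2\rho(u)$, so $\rho$ is a continuous $A$--invariant section of $TM/\cH$. The algebra $\cA_u$ is closed under adjoints. So the zero set $\cZ\subset M$ of $\rho$ consists of the points where the subspace $\cA_ue_0$ is isotropic. It has measure zero, because it lies in the proper analytic subset where $Y_1$ is tangent to $\cH$.

\begin{lemma}\label{escape}
For almost every $x$ with a non--compact orbit, there is $X\in\fa$ outside $\ft+\fa_x$ such that both half--orbits of $x$ under $X$ accumulate on $\cZ$.
\end{lemma}
\begin{proof}
Let $\theta$ be a contact form. The measure $|\theta(\rho)|^{-n-1}|\theta\wedge(d\theta)^n|$ on $M\setminus\cZ$ is $A$--invariant. Take $X=\pm Y_i$ and $\epsilon>0$. The set of points whose forward orbit under $X$ stays in $\{|\theta(\rho)|\geq\epsilon\}$ has finite measure and is forward invariant. So almost all of its points are recurrent. If $Ax$ is not compact, then some $Y_i$ lies outside $\ft+\fa_x$. Since $Ax$ is locally closed, $x$ is not recurrent for $\pm Y_i$.
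\end{proof}

\subsection{Limit orbits}

\begin{lemma}\label{limit}
For almost every $x$ with a non--compact orbit, the following holds. If $y\in\overline{Ax}\cap\cZ$ has a compact orbit, then $S_y$ is generated by a contraction.
\end{lemma}
\begin{proof}
We may assume $x\notin\cZ$. We have $A=T\times S_y$, and $S_y$ is non--trivial because $A$ is not compact. By the curve selection lemma \cite{BM}, there is an analytic arc $\gamma$ that ends at $\gamma(1)=y$ and otherwise lies in $Ax$. Replacing $x$ by another point of its orbit, we write $\gamma(\tau)=f_\tau(x)$ with a smooth curve $f_\tau\in A$, $f_0=\id$. By Lemma \ref{types}, we have to exclude two cases.
\\[1mm]
(1) \emph{Suppose that $S_y$ is generated by a saddle $X$.} For $Y\in\fa$, the vector $Y(y)$ lies in the kernel of the linear part of $X$. Since $y\in\cZ$, it is also a null vector in $\cH$. The kernel contains no such vector except zero. So $A$ fixes $y$. It acts on the fiber of $\cG$ by commuting semisimple elements, and so it is linear in suitable normal coordinates on a bounded $T$--invariant neighborhood $O_y$. The flow of $X$ has both expanding and contracting directions. Thus the set $N_y$ of points with a half--orbit in $O_y$ has measure zero.

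Countably many of the sets $O_y$ cover all points of this type. Suppose that $\gamma$ ends in one of them, and write $f_\tau=k_\tau\exp(t(\tau)X)$, where $k_\tau\in T$ and $X$ is the saddle at its center $y$. The function $t$ is continuous. It is unbounded, because $\gamma(1)\notin Ax$. Hence $x\in N_y$. So this case occurs only for $x$ in a set of measure zero.
\\[1mm]
(2) \emph{Suppose that $S_y$ is unipotent.} For a frame $u$, let $\fs_u$ be the Lie algebra generated by $\iota_u(\fa)$. We claim that for a frame $v$ at $y$, all elements of $\fs_v$ have imaginary spectrum. The space $\Pi=\cA_ve_0$ is isotropic, so its dimension is one or two. In the first case $A$ fixes $y$, and the claim follows from $A=T\times S_y$.

In the second case, take a non--zero nilpotent $s\in\iota_v(\fa_y)$, and choose $v$ as in Lemma \ref{linear}. The element $s$ commutes with $\cA_v$, so it annihilates $\Pi$. Thus $\Pi=\C e_0+\C e$, where $e$ spans the null line in $\C^n$ annihilated by $s$. The algebra $\fs_v$ preserves the flag $\C e\subset\Pi\subset\Pi^\perp\subset e^\perp$, and its eigenvalues on $\C e$ are imaginary. Its eigenvalue on $\Pi/\C e$ is a character, which is imaginary on the generators by Lemma \ref{rescale}. The form is definite on $\Pi^\perp/\Pi$, and the other two quotients are dual to $\Pi/\C e$ and $\C e$. This proves the claim.

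The characteristic polynomial of each Lie polynomial in the $\iota(Y_i)$ is constant on $\overline{Ax}$. So for a frame $u$ at $x$, all elements of $\fs_u$ have imaginary spectrum as well. On each composition factor of $V$, the algebra $\fs_u$ then acts as a sum of a compact semisimple algebra and imaginary scalars. Hence the Zariski closure of the corresponding group has the form $C\ltimes N$, with $C$ compact and $N$ unipotent.

The development $g(\tau)$ of $f_\tau(u)$ satisfies $g^{-1}\dot g\in\iota_u(\fa)$, so it lies in $C\ltimes N$. Take $\Psi=D^k\kappa(u)\neq0$. By Lemma \ref{bounded}, $g(\tau)\Psi$ is bounded. The orbits of $N$ are closed \cite{Ro}. Therefore $g(\tau)=b(\tau)j(\tau)$, where $b(\tau)$ is bounded and $j(\tau)\in N$ fixes $\Psi$. The stabilizer of $\Psi$ in $N$ is connected and unipotent, so it fixes $e_0$ by Lemma \ref{base}. Thus $g(\tau)e_0$ is bounded. In the notation of Lemma \ref{bounded}, this means that $\chi(h(\tau))$ is bounded. But
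$$0\neq\rho(u)=\chi(h(\tau))^2\rho(v(\tau)),\qquad\rho(v(1))=0,$$
which is a contradiction.
\end{proof}

\subsection{The two ends of an orbit}

\begin{prop}\label{orbits}
Every orbit of $A$ is an orbit of $T$.
\end{prop}
\begin{proof}
For $f\in A$, the condition $f(x)\in Tx$ is closed in $x$. By Lemma \ref{tame}(4), it thus suffices to show that almost every orbit is compact. Suppose the contrary, and take $x$ and $X$ satisfying Lemmas \ref{escape} and \ref{limit}. The set $\overline{Ax}\cap\cZ$ contains a compact orbit, so $A/T$ has dimension one and $A=T\times\exp(\R X)$.

The limit sets of $T\exp(tX)x$ for $t\to\pm\infty$ are therefore $A$--invariant, and they meet $\cZ$. They contain points $y_\pm$ with contractions $X_\pm\in\fa$. We denote the corresponding objects from Lemma \ref{basin} by $O_\pm$, $\cB_\pm$, $U_\pm$, $\ell_\pm$, $a_\pm$, $b_\pm$. Clearly $x\in\cB_+\cap\cB_-$.

Modulo $\ft$, the field $X_+$ is a positive multiple of $X$. Otherwise $x$ would lie in $\exp(tX_+)TO_+$ for arbitrarily large $t$. Then $X_+(x)=0$, and $Ax$ would be compact. In the same way, $X_-$ is a negative multiple of $X$ modulo $\ft$. After rescaling, we have
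$$R:=X_++X_-\in\ft.$$

We now replace $x$ by a point of the open set $\cB_+\cap\cB_-$ where $W\neq0$, and we show that $U_+=U_-$ in a frame at $x$. By Lemma \ref{basin}(3), we have $\ell_+=\ell_-$ near $x$. Both fields of planes are parallel, and the developments of short curves fill a neighborhood of the origin in $G/P$. So the two fixed planes $U_\pm\subset V$ satisfy
$$(U_+\cap z^\perp)+\C z=(U_-\cap z^\perp)+\C z$$
for all null vectors $z$ near $e_0$. Fix such a vector $z_0$, and let $e$ span $U_+\cap z_0^\perp$. For null vectors $z\in e^\perp$ near $z_0$, the plane $\C e+\C z$ meets $U_-$ non--trivially. If $e\notin U_-$, then all these $z$ lie in $\C e+U_-$. They span $e^\perp$, which has dimension $n+1\geq3$. So $n=2$ and $e\in U_-^\perp=U_-$, a contradiction. Thus $e\in U_-$. The vectors $e$ obtained from various $z_0$ span $U_+$, and so $U_+=U_-$.

It follows that at $x$, the element $\iota(R)$ preserves $U_+=U_-$, and its trace there is $-a_+-b_+-a_--b_-<0$. By invariance and continuity, the same holds for $U_\pm$ at the points $z_\pm=\lim_{t\to\infty}\exp(tX_\pm)x$. The field $R$ lies in $\ft$, so $\iota(R)$ has imaginary spectrum at each zero of $R$. Hence $R(z_\pm)\neq0$.

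If $b_+<a_+$, then $z_+$ is an isolated zero of $X_+$. So it is fixed by $T$, a contradiction. The same applies to $X_-$. Thus $a_\pm=b_\pm$, and $\iota(R)$ acts on $U_+$ by a real scalar at $x$, and so also at $z_+$. In a suitable frame at $z_+$, it commutes with $E+B$. It therefore preserves the plane $\C e_0+\C e_+$, which is dual to $U_+$, and it acts on this plane by a scalar too. So $\iota(R)\in\fp$ and $R(z_+)=0$. This is the final contradiction.
\end{proof}

\section{Invariant contact forms}

We now drop the assumption on the orientation of $TM/\cH$ where it is not stated.

\begin{thm}\label{structure}
Let $M$ be a closed real--analytic non--flat Lorentzian CR geometry with $TM/\cH$ orientable that satisfies $(\ref{ext})$. Then $\Aut(M)$ has finitely many components. If $K\subset\Aut(M)$ is a maximal compact subgroup, then:
\begin{enumerate}
\item each $K$--invariant scale is invariant under $\Aut(M)$, and
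\item each orbit of $\Aut(M)$ is an orbit of $K$.
\end{enumerate}
\end{thm}
\begin{proof}
The transformations that keep the orientation form a subgroup of index at most two. So the first claim is Lemma \ref{tame}(1).

Let $\fa$ be any maximal abelian subalgebra, and let $\theta$ be a $T$--invariant contact form. Take a basis $R_i$ of $\ft$. The torus acts freely on a dense open set. On this set, Proposition \ref{orbits} shows that each $Y\in\fa$ has the form $\sum f_iR_i$ with $T$--invariant functions $f_i$. So $Y$ preserves $\theta\wedge(d\theta)^n$, and being a contact vector field, it preserves $\theta$. Thus
\begin{equation}\label{scale}
A\text{ preserves each }T\text{--invariant scale.}
\end{equation}
In particular, $\Ad(A)$ preserves the norm $\max_M|\theta(Y')|$ on $\aut(M)$.

Each element of $\aut(M)$ lies in some $\fa$, so its adjoint action is semisimple with imaginary spectrum. Therefore $\aut(M)$ is the sum of its center and a compact semisimple ideal. Let $Z$ and $K'$ be the corresponding connected subgroups. The group $K$ contains $K'$ and the maximal torus of $Z$, and $\Aut(M)=KZ$. Let $A$ be the product of $Z$ and a maximal torus of $K'$. Then $T\subset K$, and the two claims follow from $(\ref{scale})$ and Proposition \ref{orbits}.
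\end{proof}

\begin{thm}\label{main}
Let $M$ be a closed real--analytic Lorentzian CR geometry. Suppose that the fundamental group of $M$ is finite or, more generally, that the local infinitesimal automorphisms have finite monodromy. If $\Aut(M)$ is essential, then $M$ is finitely covered by the standard model.

In particular, if $M$ is simply connected, then $\Aut(M)$ is essential if and only if $M$ is the standard model.
\end{thm}
\begin{proof}
Let $M'\to M$ be the smallest covering that satisfies $(\ref{ext})$ and on which $TM'/\cH$ is orientable. It is finite and regular, and all CR transformations of $M$ lift to it. If $M$ is not flat, then Theorem \ref{structure} provides a scale on $M'$ invariant under $\Aut(M')$. It descends to an invariant scale on $M$, which contradicts the assumption.

So $M$ is flat. Since $G$ has trivial center, the holonomy of the flat structure on $M'$ is trivial. We obtain a local equivalence $M'\to G/P$. It is a covering because $M'$ is closed, and it is bijective because $G/P$ is simply connected. Finally, the group of the standard model is essential, since $\exp(tE)$ fixes the origin and rescales $TM/\cH$ there.
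\end{proof}

\section{Simply connected non--flat CR geometries}

We show that neither the signature nor the conclusion in Theorem \ref{main} can be improved. A closed simply connected flat CR geometry is the standard model, and for $p\geq1$ this has second Betti number $1$. We use this to see that our examples are not flat.

\subsection{Essential transformations in higher signature}

We replace the Hopf quotient used in \cite{F2,CCM} by a quotient of the type introduced by Calabi and Eckmann \cite{CE}.

\begin{exam}\label{hopf}
Let $2\leq p\leq q$, and let $Q$ be a Hermitian form of signature $(p-2,q-2)$ on $\C^{n-4}$. On $(\C^2\setminus0)\times(\C^n\setminus0)$, we use the coordinates $z\in\C^2$ and $(w,\alpha,\beta,\gamma)\in\C^2\times\C\times\C\times\C^{n-4}$. The group $\C$ acts by
$$t\cdot(z,w,\alpha,\beta,\gamma)=(e^{it}z,\,e^{(2+i)t}w,\,e^t\alpha,\,e^t\beta,\,e^t\gamma).$$
The imaginary part of $t$ normalizes $|z|$, and the real part then normalizes the norm of the other coordinates. So the quotient is a complex manifold diffeomorphic to $S^3\times S^{2n-1}$. The action multiplies the real--analytic function
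$$F=\re\big(|z|^{2i-2}(\bar z_1w_1+\bar z_2w_2)\big)+2\re(\alpha\bar\beta)+Q(\gamma)$$
by $e^{2\re\, t}$. Thus $F=0$ defines a closed subset $M$ of the quotient.

The group $SU(2)$, acting on $z$ and $w$ simultaneously, preserves $F$. So it suffices to compute at $z=(1,0)$. The slice $z=(1,\zeta)$ gives holomorphic coordinates on the quotient, in which
$$F=\re\big((1+|\zeta|^2)^{i-1}(w_1+\bar\zeta w_2)\big)+2\re(\alpha\bar\beta)+Q(\gamma).$$
Since $\partial F/\partial w_1\neq0$, the set $M$ is a hypersurface, and $d\zeta,dw_2,d\alpha,d\beta,d\gamma$ are coordinates on $\cH$. At $\zeta=0$, the Levi form is
$$\re\big((i-1)w_1\big)|d\zeta|^2+\re(dw_2\,d\bar\zeta)+2\re(d\alpha\,d\bar\beta)+Q(d\gamma).$$
It has signature $(p,q)$.

For $z=(1,0)$, the equation $F=0$ expresses $\re\, w_1$ by the other $2n-1$ real coordinates, and it is homogeneous under a weighted dilation. So its intersection with $S^{2n-1}$ is a sphere. Using $SU(2)$, we get $M\cong S^3\times S^{2n-2}$. Hence $M$ is simply connected and not flat.

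The real flow $(z,w,\alpha,\beta,\gamma)\mapsto(z,e^{-2t}w,\alpha,e^{-2t}\beta,e^{-t}\gamma)$ commutes with the action of $\C$ and multiplies $F$ by $e^{-2t}$. It fixes the point with $z=(1,0)$, $\alpha=1$ and all other coordinates zero, and it acts on $TM/\cH$ at this point by $e^{-2t}$. So this flow is essential.
\hspace{\fill}$\Diamond$
\end{exam}

Together with Theorem \ref{main} and the result of \cite{Sc} for $p=0$, this gives the following.

\begin{cor}\label{all}
Let $0\leq p\leq q$ and $p+q\geq2$. The standard model is the only closed simply connected real--analytic CR geometry of signature $(p,q)$ with an essential group of CR transformations if and only if $p\leq1$.
\end{cor}

\subsection{A non--compact group in Lorentzian signature}

The next CR structure is a special case of Biquard's twistor construction for quaternionic contact manifolds \cite{Bi}. The flow on it is a shear along torus orbits, as in D'Ambra's example in higher signature \cite{DA}.

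\begin{exam}\label{k3}
Let $S$ be the Fermat quartic surface, with the Ricci--flat K\"ahler metric in the hyperplane class. Let $\Omega=(\Omega_1,\Omega_2,\Omega_3)$ be its triple of hyperk\"ahler forms. The Picard number of $S$ is $20$, so these forms span a rational subspace of $H^2(S,\R)$, and the periods of $\Omega$ form a lattice $\Lambda\subset\R^3$. There is a principal $\R^3/\Lambda$--bundle $N\to S$ with a real--analytic connection form $\eta$ satisfying $d\eta=\Omega$. The periods exhaust $\Lambda$, so $N$ is simply connected and $b_2(N)=19$.

Consider the twistor space $S\times S^2$, see \cite{HKLR}. For $\nu\in S^2\subset\R^3$, the form $\nu\cdot\Omega$ is the K\"ahler form of the corresponding complex structure. The holomorphic two--form is $\mu\cdot\Omega$, where $\mu(\zeta)\in\C^3$ depends holomorphically on a local coordinate $\zeta$ on $S^2$ and satisfies $\mu\cdot\mu=\mu\cdot\nu=0$. Differentiating the last equation, we get $d\nu=c\bar\mu\,d\zeta+\bar c\mu\,d\bar\zeta$ with $c\neq0$.

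On $M=N\times S^2$, let $\mathcal I$ be the span of $\theta=\nu\cdot\eta$, of $\lambda=\mu\cdot\eta$ and of the $(1,0)$--forms of the twistor space. We have
$$d\lambda=\mu\cdot\Omega+d\zeta\wedge(\mu'\cdot\eta),\qquad d\theta=\nu\cdot\Omega+c\,d\zeta\wedge\bar\lambda+\bar c\,d\bar\zeta\wedge\lambda.$$
So $\mathcal I$ generates a differential ideal. It defines a CR structure with $\cH=\ker\theta$ and of signature $(1,3)$. The manifold $M$ is closed and simply connected, and it is not flat because $b_2(M)=20$.

The flow $(x,\nu)\mapsto(x\cdot\exp(t\nu),\nu)$ pulls $\eta$ back to $\eta+t\,d\nu$. It thus preserves $\theta$ and changes $\lambda$ by a multiple of $d\zeta$. So it consists of CR transformations. Their differentials are unbounded, and therefore $\Aut(M)$ is not compact. The conclusion of \cite{MP} thus fails for Lorentzian CR geometries, while the contact form $\theta$ is preserved by the flow, in agreement with Theorem \ref{structure}.
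\hspace{\fill}$\Diamond$
\end{exam}

\end{document}
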